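\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsmath}
\usepackage[english]{babel}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\FFF}{\mathcal{F}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vz}{\mathbf{z}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
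\newenvironment{known}[1]{\par\medskip\noindent\textbf{Theorem #1.}\itshape}{\par\medskip}
\newenvironment{proof}[1][Proof]{\par\smallskip\noindent\textsc{#1. }}{\hspace*{\fill}$\boxtimes$\par\medskip}

\begin{document}

\title{Roth's theorem for values of Mahler functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the algebraic points at which all Mahler functions obey Roth's theorem. Let $\alpha$ be algebraic with $0<|\alpha|<1$. If $\alpha^N+\alpha^{-N}$ is irrational for every $N\ge1$, then each real irrational value at $\alpha$ of a Mahler function, of any order and with any algebraic coefficients, has irrationality exponent two. At every other such $\alpha$ the exponents are unbounded. If the norm of $\alpha$ is not $\pm1$ and all positive powers of $\alpha$ have degree greater than $n$, we also prove that the real transcendental values satisfy $w_n=n$. By the same method, the sum and the product of an irrational automatic number and a real irrational algebraic number always have irrationality exponent two.
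\end{abstract}

\section{Introduction}

Let $\Qb\subset\CC$ be the field of algebraic numbers. A series $f\in\Qb[[z]]$ is a \emph{Mahler function} if
$$
P_0(z)f(z)+P_1(z)f(z^d)+\cdots+P_m(z)f(z^{d^m})=0
$$
for some integers $d\ge2$, $m\ge1$ and polynomials $P_i\in\Qb[z]$ with $P_0P_m\ne0$. Such a series has its coefficients in a number field, converges near zero and continues meromorphically to the open unit disc. For fixed $d$ these functions form a $\Qb$-algebra, which contains the generating series of all $d$-automatic sequences. For this background see \cite{nishioka,af_liouville,af_disjoint}. Whenever we write $f(\alpha)$, it is understood that $\alpha$ is algebraic, that $0<|\alpha|<1$ and that $\alpha$ is not a pole of $f$.

For a real irrational $\xi$, the \emph{irrationality exponent} $\mu(\xi)$ is the supremum of those $\mu$ for which $|\xi-p/q|<q^{-\mu}$ holds for infinitely many rationals $p/q$. More generally, $w_n(\xi)$ is the supremum of those $w$ for which
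$$
0<|p_0+p_1\xi+\cdots+p_n\xi^n|\le(\max|p_l|)^{-w}
$$
has infinitely many integer solutions. Thus $\mu=w_1+1$. The box principle gives $w_n(\xi)\ge n$ unless $\xi$ is algebraic of degree at most $n$. The theorems of Roth and Schmidt state that equality holds for algebraic numbers of degree greater than $n$.

We ask when the same is true for $\xi=f(\alpha)$. For $E$-functions with rational coefficients at rational points, the analogue of Roth's theorem was proved by Fischler and Rivoal \cite{fr}. For Mahler functions it cannot hold without restriction, because Bugeaud \cite{bugeaud_2008} realised every rational $\mu\ge2$ as the exponent of an automatic number.

Earlier work follows two directions. The first computes $\mu(f(1/b))$, for integers $b$ and particular equations, from Hankel determinants or continued fractions. It starts with Bugeaud's proof \cite{bugeaud_2011} that the Thue--Morse numbers have exponent two, which Bugeaud, Han, Wen and Yao \cite{bhwy} extended to large families. Badziahin \cite{badziahin_cf} studied the products
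\begin{equation}\label{eq_prod}
g(x)=x^{-1}\prod_{k=0}^\infty P(x^{-d^k}),\qquad P\in\QQ[x],\quad P(0)=1,\quad\deg P<d,
\end{equation}
and showed that their continued fractions decide whether $\mu(g(b))=2$. He later found an exact formula \cite{badziahin_spec}; see also Rajchert \cite{rajchert}.

\begin{known}{B}
Let $g\in\QQ((x^{-1}))\setminus\QQ(x)$ satisfy $B(x)g(x)=A(x)g(x^d)$ with $A,B\in\QQ[x]$. Let $b$ be an integer in its domain of convergence, with $|b|\ge2$ and $A(b^{d^k})B(b^{d^k})\ne0$ for all $k\ge0$. Then $\mu(g(b))=1+\limsup d_{k+1}/d_k$, where $d_k$ are the degrees of the denominators of the convergents of $g$.
\end{known}

These methods lose their sharpness already at rational points $a/b$ with $|a|>1$, where they give upper bounds \cite{vaananen}. The second direction treats general functions and proves that the exponents are finite. After the results of Adamczewski and Cassaigne \cite{ac} and of Bell, Bugeaud and Coons \cite{bbc} at the points $1/b$, Adamczewski and Faverjon \cite{af_liouville} recently settled the general case.

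\begin{known}{AF}
If $f$ is a Mahler function, then $f(\alpha)$ is not a Liouville number. More generally, it is not a $U$-number.
\end{known}

\subsection{Main results}

Our main theorem replaces the finiteness of $\mu$ in Theorem AF by the exact value two, at every point where this is possible for all functions at once. It needs no information about the equation, the Hankel determinants or the continued fraction of $f$.

\begin{theorem}\label{th1}
For an algebraic number $\alpha$ with $0<|\alpha|<1$ the following are equivalent.
\begin{enumerate}
\item The number $\alpha^N+\alpha^{-N}$ is irrational for every integer $N\ge1$.
\item We have $\mu(f(\alpha))=2$ for every Mahler function $f$ such that $f(\alpha)\in\RR\setminus\QQ$.
\end{enumerate}
If they fail, then the exponents $\mu(f(\alpha))$ are unbounded as $f$ varies.
\end{theorem}

The proof is in Section \ref{sec_roth}. The first condition excludes only those $\alpha$ which have a positive power that is rational, or quadratic of norm one. It holds, for instance, if $1/\alpha$ is a Salem number or a Pisot number of degree at least three. For such $\alpha$ the number $\sum_k\alpha^{d^k}$ has exponent two for every $d$, whereas at $\alpha=1/b$ it has exponent $d$. Similarly, the product \eqref{eq_prod} with $d=3$ and $P=(1+x)^2$ has exponent $12/5$ at all integers $b\ge2$ \cite{badziahin_cf,badziahin_spec}, but it has exponent two at $b=2+\sqrt2$.

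The next result is an analogue of Schmidt's theorem.

\begin{theorem}\label{th2}
Suppose that the norm of $\alpha$ over $\QQ$ is not $\pm1$ and that $\alpha^N$ has degree greater than $n$ for every $N\ge1$. Then $w_n(f(\alpha))=n$ for every Mahler function $f$ such that $f(\alpha)$ is real and transcendental.
\end{theorem}

For real $\alpha$ the range of $n$ is optimal. Indeed, if $\alpha^N$ has degree at most $n$, then the partial sums of $\sum_k\alpha^{Nd^k}$ show that $w_n$ of this number tends to infinity with $d$.

At rational points, exponents greater than two come only from functions with rational coefficients.

\begin{theorem}\label{th3}
Let $\alpha$ be rational and let $f$ be a Mahler function such that $\xi=f(\alpha)$ is real and transcendental.
\begin{enumerate}
\item If $\mu(\xi)>2$, then $\xi=g(\alpha)$ for some Mahler function $g\in\QQ[[z]]$.
\item Let $f\in\QQ[[z]]$, and let $P$ be a non-constant polynomial whose coefficients generate a real number field of degree greater than $n$. Then $w_n(P(\xi))=n$.
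\end{enumerate}
\end{theorem}

Theorems \ref{th2} and \ref{th3} are proved in Section \ref{sec_wn}. Irrational automatic numbers are transcendental \cite{ab}, so we obtain the following.

\begin{corollary}\label{cor1}
Let $\xi$ be an irrational automatic number and let $\theta$ be a real algebraic number of degree greater than $n\ge1$. Then $w_n(\theta+\xi)=w_n(\theta\xi)=n$. In particular, $\mu(\theta+\xi)=\mu(\theta\xi)=2$.
\end{corollary}

The closest result known to us is the same statement for $\theta+\sum_k10^{-k!}$, proved in the recent preprint \cite{lacunary}. Theorems \ref{th1} and \ref{th2} suggest a common generalisation, which we leave open when $n\ge2$ and the norm of $\alpha$ is $\pm1$.

\begin{conjecture}
If $\alpha^N+\alpha^{-N}$ has degree greater than $n$ for all $N\ge1$, then every real transcendental value of a Mahler function at $\alpha$ satisfies $w_n=n$.
\end{conjecture}

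Here is the idea behind Theorem \ref{th1}. The functional equation writes $\xi$, for each $k$, as a linear combination of fixed series evaluated at $\alpha^{d^k}$. A rational approximation to $\xi$ is fixed by the Galois group, so it approximates every conjugate combination at the corresponding place. The Subspace Theorem turns very good approximations into a single rational function on a torus which is close to all the conjugate series. We show that the coefficients attached to multiplicatively independent conjugates of $\alpha$ can be varied independently. Sending one group of them to infinity shows that no such rational function exists. The proof is ineffective.

\medskip\noindent{\bf Remark.} Several of our tools have precedents. Multiplying a small linear form by many $S$-unit monomials is a device of Corvaja and Zannier \cite{cz_ratio}, developed by Levin \cite{levin}. Corvaja and Zannier also applied the Subspace Theorem to Mahler's method \cite{cz_new} and to continued fractions of power sums \cite{cz_cf}. We use filtered spaces as Faltings and W\"ustholz do \cite{fw}, and we treat coefficients of small height as in Roth's theorem with moving targets \cite{vojta}. Lemma \ref{lem_red} adapts the reduced forms of difference Galois theory \cite{ps}. Proposition \ref{prop_ind} is a counterpart of the independence of power series in pairwise independent monomials used in \cite{af_disjoint}; our monomials need not lie in a half-space. Proposition \ref{prop_locus} replaces a dynamical Mordell--Lang statement, of the kind proved over $\mathbb P^1$ by Ghioca and Xie \cite{gx}.

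\section{Mahler systems on tori}\label{sec_sys}

Let $\Gamma$ be a free abelian group of finite rank $r$, written multiplicatively, and let $T=\mathrm{Hom}(\Gamma,\Qb^\times)$. We regard the elements of $\Gamma$ as monomials on $T$, so that $\Qb(T)$ is the fraction field of $\Qb[\Gamma]$. Let $\Theta\subset T$ be the group of points whose order divides a power of $d$. For $T=\Gm$ we denote it by $\Theta_1$. The group $\Theta$ is Zariski dense in $T$. It is divisible, so it acts trivially on every finite set.

A \emph{system} is a matrix $B\in\GL_m(\Qb(T))$. Put $B^{(j)}(z)=B(z)B(z^d)\cdots B(z^{d^{j-1}})$. For $\zeta\in\Theta$ with $\zeta^{d^j}=1$, the matrix
$$
c_\zeta(z)=B^{(j)}(z)B^{(j)}(\zeta z)^{-1}
$$
does not depend on $j$, and
\begin{equation}\label{eq_coc}
c_{\zeta\eta}(z)=c_\zeta(z)c_\eta(\zeta z),\qquad
c_\zeta(z)=B(z)\,c_{\zeta^d}(z^d)\,B(\zeta z)^{-1}.
\end{equation}
A solution of $F(z)=B(z)F(z^d)$ satisfies $F(z)=c_\zeta(z)F(\zeta z)$. For $m\times m$ matrices $Y$ put
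$$
\Phi(z,Y)=(z^d,YB(z)),\qquad\tau_\zeta(z,Y)=(\zeta z,Yc_\zeta(z)).
$$
The maps $\tau_\zeta$ form a birational action of $\Theta$ which commutes with left multiplication of $Y$ by constant matrices. If $\zeta^{d^j}=1$, then $\Phi^j\circ\tau_\zeta=\Phi^j$. All orbits below are orbits of $\Theta$.

A point $z_0\in T$ is \emph{admissible} if every $c_\zeta$ is defined and invertible at $z_0$. By \eqref{eq_coc}, all points of $\Theta z_0$ are then admissible. If $T=\Gm$, every point of sufficiently large height is admissible.

For $s\in\GL_m(\Qb(T))$, the system $s(z)B(z)s(z^d)^{-1}$ is called \emph{equivalent} to $B$. Its solutions are the vectors $sF$, and its cocycle is $s(z)c_\zeta(z)s(\zeta z)^{-1}$.

\begin{lemma}\label{lem_orb}
Let $G\subset\GL_m$ be a closed subgroup in which all $c_\zeta$ take their values. Let $z_0$ be admissible and let $X\subset T\times G$ be the Zariski closure of the orbit of $(z_0,1)$.
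\begin{enumerate}
\item The variety $X$ is irreducible. There is a closed subgroup $H\subset G$ such that $HX=X$ and the fibre of $X$ over $\zeta z_0$ is $Hc_\zeta(z_0)$ for all $\zeta\in\Theta$.
\item There is a rational map $\psi$ from $T$ to $H\backslash G$ with $\psi(\zeta z)=\psi(z)c_\zeta(z)$.
\item If $T=\Gm$, every point of $X$ lying over an admissible point has a dense orbit in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\tau_\zeta$ is an isomorphism between open sets containing all fibres over $\Theta z_0$, and it permutes the orbit. Hence $\Theta$ permutes the irreducible components of $X$, and so fixes each of them. A component through $(z_0,1)$ therefore contains the whole orbit and equals $X$.

Let $H=\{g\in G:gX=X\}$. If $(z_0,g)\in X$, then $X$ contains the orbit of this point, whose closure is $gX$. So $g\in H$. This describes the fibre over $z_0$, and $\tau_\zeta$ gives the other fibres.

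The image of $X$ in $T\times(H\backslash G)$ is closed and irreducible, and it has exactly one point over each point of the dense set $\Theta z_0$. In characteristic zero it is therefore the graph of a rational map $\psi$. This graph is stable under $\Theta$, which gives the second claim.

In the third claim, the closure of the orbit projects onto a cofinite subset of $\Gm$. So it contains a point $(\zeta z_0,hc_\zeta(z_0))$ with $h\in H$. It then contains the closure of the orbit of this point, which is $hX=X$.
\end{proof}

\begin{definition}
A system on $\Gm$ is \emph{reduced with group $G$} if $G$ is connected, all $c_\zeta$ take their values in $G$, and $X=\Gm\times G$ in Lemma \ref{lem_orb}.
\end{definition}

By the third claim, this does not depend on $z_0$. We shall use the following case of a theorem of Steinberg \cite[Theorem 1.9]{steinberg}.

\begin{known}{St}
Every principal homogeneous space under a connected linear algebraic group over $\Qb(x)$ has a point over $\Qb(x)$.
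\end{known}

\begin{lemma}\label{lem_red}
For every system $B$ on $\Gm$ there is $e\ge1$ such that $B(x^{e'})$ is equivalent to a reduced system for every positive multiple $e'$ of $e$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem_orb} with $G=\GL_m$, and let $H^\circ$ be the identity component of $H$. Then $C=H^\circ\backslash X$ is an irreducible curve over the $x$-line, and $\Theta_1$ acts on it birationally. The branch points of $\Qb(C)/\Qb(x)$ are permuted by $\Theta_1$, so they lie in $\{0,\infty\}$. Hence $\Qb(C)=\Qb(y)$ with $y^e=x$.

An element $\zeta$ acts by $y\mapsto\eta y$ with $\eta^e=\zeta$. The map $\zeta\mapsto\eta$ is an injective endomorphism of $\Theta_1$, so it is bijective. Theorem St gives a matrix $s\in\GL_m(\Qb(y))$ such that the generic fibre of $X\to C$ is $H^\circ s(y)$. Therefore
$$
s(y)\,c_{\eta^e}(y^e)\,s(\eta y)^{-1}\in H^\circ(\Qb(y))\qquad\mbox{for all }\eta\in\Theta_1.
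$$
This is the cocycle of the system $s(y)B(y^e)s(y^d)^{-1}$. The birational map $(y,h)\mapsto(y^e,hs(y))$ from $\Gm\times H^\circ$ to $X$ sends orbits over points of large height onto orbits. By Lemma \ref{lem_orb} these are dense, so the new system is reduced with group $H^\circ$.

Finally, the substitution $y\mapsto y^a$ keeps a system reduced, because the finite map $(y,h)\mapsto(y^a,h)$ sends orbits onto orbits.
\end{proof}

\begin{lemma}\label{lem_char}
Let $B$ be reduced with group $G$. Let $\chi$ be a homomorphism of algebraic groups from $G$ to $\Ga$, respectively to $\Gm$. Suppose that for all $\zeta\in\Theta_1$
$$
\chi(c_\zeta(x))=\kappa(\zeta)+\varphi(\zeta x)-\varphi(x),\quad\mbox{respectively}\quad
\chi(c_\zeta(x))=\kappa(\zeta)\frac{\varphi(\zeta x)}{\varphi(x)},
$$
with constants $\kappa(\zeta)$ and a rational function $\varphi$. Then $\chi$ is trivial.
\end{lemma}

\begin{proof}
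By \eqref{eq_coc}, $\kappa$ is a homomorphism. Since there is a dense orbit, every invariant rational function on $\Gm\times G$ is constant. In the additive case $\kappa=0$, because $\Theta_1$ is a torsion group. Then $\chi(g)-\varphi(x)$ is invariant, and $\chi$ is trivial.

In the multiplicative case choose a rational representation $\rho$ of $\GL_m$ whose restriction to $G$ has $\chi$ as a subquotient. The rule $(\zeta\cdot F)(x)=\rho(c_\zeta(x))F(\zeta x)$ defines a finite-dimensional semilinear representation of $\Theta_1$ over $\Qb(x)$. One of its composition factors is given by the scalar cocycle $\kappa$. By \eqref{eq_coc}, this representation is isomorphic to the one given by $\rho(c_{\zeta^{d^i}}(x^{d^i}))$. Hence every $\kappa^{d^i}$ gives a composition factor.

By the Jordan--H\"older theorem two of these factors are isomorphic. Thus $\kappa(\zeta)^a=\varphi_1(\zeta x)/\varphi_1(x)$ for some $a\ge1$ and some rational function $\varphi_1$. Then $\chi(g)^a\varphi(x)^{-a}\varphi_1(x)^{-1}$ is invariant. So $\chi^a$ is trivial, and so is $\chi$, because $G$ is connected.
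\end{proof}

A monomial is \emph{primitive} if it belongs to a basis of $\Gamma$.

\begin{proposition}\label{prop_ind}
Let $x_1,\dots,x_D\in\Gamma$ be primitive and pairwise multiplicatively independent. Let $B_1,\dots,B_D$ be reduced systems with groups $G_1,\dots,G_D$. Put
$$
B=\mathrm{diag}(B_1(x_1),\dots,B_D(x_D)),\qquad G=G_1\times\cdots\times G_D.
$$
Then the orbit of $(z_0,1)$ is dense in $T\times G$ for every admissible $z_0$.
\end{proposition}

\begin{proof}
We have to show that $H=G$ in Lemma \ref{lem_orb}. For $i\ne i'$ the map $(x_i,x_{i'}):\Theta\to\Theta_1^2$ is onto. So the orbit has dense image in $(\Gm\times G_i)\times(\Gm\times G_{i'})$. The closure of its image in $T\times G_i\times G_{i'}$ is stable under translation by $\Theta\cap\ker(x_i,x_{i'})$, and hence by a subtorus of dimension $r-2$. Counting dimensions, this closure is all of $T\times G_i\times G_{i'}$. By looking at a general fibre over $\Theta z_0$ we see that $H$ maps onto $G_i\times G_{i'}$. The same argument with one index settles the case $D=1$.

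Let $D\ge2$ and fix $i$. For each $i'\ne i$ take an element of $H$ with trivial $i'$th component and an arbitrary prescribed $i$th component. The iterated commutator of these $D-1$ elements is trivial outside the $i$th component. Hence $H$ contains the $(D-1)$th term of the lower central series of $G$. In a nilpotent group, no proper subgroup maps onto the abelianisation. So, if $H\ne G$, the connected commutative group $G/H[G,G]$ is non-trivial. There is then a homomorphism $\chi$ from $G$ to $\Ga$ or $\Gm$ which is trivial on $H$, and whose restriction $\chi_i$ to some $G_i$ is non-trivial.

Write $c_{l,\zeta}$ for the $l$th block of $c_\zeta$; it is a function of $x_l$. The rational function $\varphi=\chi\circ\psi$ satisfies
\begin{equation}\label{eq_cob}
\varphi(\zeta z)-\varphi(z)=\sum_{l=1}^D\chi_l(c_{l,\zeta}),\quad\mbox{respectively}\quad
\frac{\varphi(\zeta z)}{\varphi(z)}=\prod_{l=1}^D\chi_l(c_{l,\zeta}).
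\end{equation}
Write $\Gamma=x_i^\ZZ\times\Gamma'$, order $\Gamma'$, and embed $\Qb(T)$ in the field of Hahn series $\Qb(x_i)((\Gamma'))$. Translations act on these series term by term. For $l\ne i$, a non-zero rational function of $x_l$ becomes a Laurent series in $x_l$ or in $x_l^{-1}$. Its coefficient at $1\in\Gamma'$ is a constant, and its leading coefficient is a constant times a power of $x_i$.

In the additive case take the coefficient at $1\in\Gamma'$ in \eqref{eq_cob}. In the multiplicative case take the leading coefficient. We get a rational function $\varphi_i$ such that, with $\eta=x_i(\zeta)$,
$$
\chi_i(c_{i,\zeta})=\kappa(\eta)+\varphi_i(\eta x_i)-\varphi_i(x_i),\quad\mbox{respectively}\quad
\chi_i(c_{i,\zeta})=\kappa(\eta)x_i^{a(\eta)}\frac{\varphi_i(\eta x_i)}{\varphi_i(x_i)}.
$$
Here $\kappa(\eta)$ is a constant and $a(\eta)\in\ZZ$. By \eqref{eq_coc}, $a$ is a homomorphism from $\Theta_1$ to $\ZZ$, so $a=0$. Lemma \ref{lem_char} now says that $\chi_i$ is trivial, a contradiction.
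\end{proof}

\section{Conjugates of a Mahler value}\label{sec_conj}

We write $h$ for the absolute logarithmic Weil height.

\begin{lemma}\label{lem_norm}
Let $\xi=f(\alpha)$ for a Mahler function $f$. There are a column $F$ of series in $\Qb[[z]]$ and a system $A$ on $\Gm$ with $F(z)=A(z)F(z^d)$ such that for every large $k$
\begin{equation}\label{eq_rep}
\xi=\ve F(\beta),\qquad\beta=\alpha^{d^k},
\end{equation}
where $\ve$ is an algebraic row depending on $k$. All these data are defined over the field generated by $\alpha$ and by the coefficients of $f$.
\end{lemma}

\begin{proof}
By linear algebra the equation of $f$ can be chosen over the stated field. It gives $F_0(z)=A_0(z)F_0(z^d)$, where $F_0$ has the entries $f(z^{d^i})$, $0\le i<m$, and $A_0$ is invertible. Let $J$ be the number of poles of $A_0$, counted with multiplicity. Let $F$ consist of the columns $(z\frac{\partial}{\partial z})^jF_0$ for $0\le j\le J$. It satisfies a block triangular system with diagonal blocks $d^jA_0$. The points $\alpha^{d^i}$ are distinct, so $A_0^{(k)}$ has a pole of order at most $J$ at $\alpha$. Now compare the constant terms at $z=\alpha$ in the first row of $F_0(z)=A_0^{(k)}(z)F_0(z^{d^k})$.
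\end{proof}

Let $K_0\subset\CC$ be a finite Galois extension of $\QQ$ containing these data, and put $\Sigma=\mathrm{Gal}(K_0/\QQ)$. If $K\supset K_0$ is a number field and $v:K\to\CC$ is an embedding, let $\sigma(v)$ be the element of $\Sigma$ with $v\circ\sigma(v)=\mathrm{id}$. Each element of $\Sigma$ arises from the same number of embeddings. Embeddings and automorphisms act on series through their coefficients.

\begin{proposition}\label{prop_data}
After replacing $d$ by a power, there are a number field $K\supset K_0$, a torus $T$, a system $B$ as in Proposition \ref{prop_ind} defined over $K$, and a point $\vz_0\in T(K)$ with the following properties.
\begin{enumerate}
\item[(a)] The map $\gamma\mapsto\gamma(\vz_0)$ is injective on $\Gamma$. The matrix $B$ is defined and invertible at all points $\vz_k=\vz_0^{d^k}$. We put $\Lambda_k=B^{(k)}(\vz_0)$.
\item[(b)] For each $\sigma\in\Sigma$ there are an index $i$, a monomial $y_\sigma\in\{x_i,x_i^{-1}\}$, a row $\ve_\sigma\in K^m$ and a solution $F_\sigma\in K((y_\sigma))^m$ of $B$ supported in the $i$th block. Every index $i$ occurs.
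\item[(c)] There are positive integers $n_0,n_1,\dots,n_D$ such that $y_\sigma(\vz_0)^{n_i}=\sigma(\alpha)^{n_0}$ whenever $y_\sigma=x_i^{\pm1}$.
\item[(d)] If $\sigma=\sigma(v)$, then $\ve_\sigma\Lambda_kF_\sigma(\vz_k)$ converges to $\xi$ in the embedding $v$, for every $k\ge0$.
\item[(e)] If $\alpha\in\QQ$, then for all $\sigma$ and $v$ this series converges to $\xi_{v\sigma}$. Here $\xi_\rho=(\rho\ve)(\rho F)(\beta)$ for $\rho\in\Sigma$, with one fixed representation \eqref{eq_rep}.
\end{enumerate}
\end{proposition}

\begin{proof}
The group generated by the conjugates of $\beta$ is the product of a finite group and a free abelian group $\Gamma_0$. Accordingly write $\sigma\beta=\epsilon_\sigma\gamma_\sigma$. After increasing $k$ in \eqref{eq_rep} and replacing $d$ by a power, we have $\epsilon_\sigma^d=\epsilon_\sigma$. Then $(\sigma F)(\epsilon_\sigma x)$ is a solution of the system $(\sigma A)(\epsilon_\sigma x)$.

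All $\gamma_\sigma$ have the same positive height. So two of them are multiplicatively dependent only if they are equal or mutually inverse. Choose one representative $\gamma_i$, $1\le i\le D$, of each class of dependent ones. For each $i$ form the direct sum of the systems $(\sigma A)(\epsilon_\sigma x^{\pm1})$ over all $\sigma$ with $\gamma_\sigma=\gamma_i^{\pm1}$, the two signs being the same. Let $e$ satisfy Lemma \ref{lem_red} for all $D$ sums.

Let $\Gamma\subset\Qb^\times$ be generated by one $e$th root of each element of a basis of $\Gamma_0$. Then $\gamma_i=x_i^{e_i}$, where $x_i\in\Gamma$ is primitive and $e_i$ is a positive multiple of $e$. Substitute $x=x_i^{e_i}$ in the $i$th sum, and pass to an equivalent reduced system $B_i$ by a matrix $s_i$. Let $F_\sigma$ be obtained from $(\sigma F)(\epsilon_\sigma y_\sigma^{e_i})$ by adding zero entries and multiplying by $s_i$.

The inclusion $\Gamma\subset\Qb^\times$ is a point of $T$. Let $\vz_0$ be its $d^{k_0}$th power, and replace $\beta$ in \eqref{eq_rep} by $\beta^{d^{k_0}}$. Then $\epsilon_\sigma y_\sigma(\vz_0)^{e_i}=\sigma\beta$, which gives (c). For large $k_0$, the matrices $B_i$ and $s_i$ are defined and invertible at all $\vz_k$, and the series in (d) and (e) converge. Let $\ve_\sigma$ be obtained from $\sigma\ve$ by adding zero entries and multiplying by $s_i(\vz_0)^{-1}$. Then (d) and (e) hold for $k=0$, and the functional equation gives them for all $k$.
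\end{proof}

We split $\Sigma$ into \emph{rays} according to the value of $y_\sigma$, and into $D$ \emph{lines} according to the index $i$. By (c), the rays correspond to the conjugates of $\alpha^{n_0}$, so they all have the same size. If $\alpha^{n_0}$ is conjugate to its inverse, then every line consists of two rays. Otherwise every line is a single ray. In particular,
\begin{equation}\label{eq_D}
D=1\quad\Longrightarrow\quad\alpha^{n_0}+\alpha^{-n_0}\in\QQ.
\end{equation}

\section{Relation with the Subspace Theorem}\label{sec_sub}

From now on $\xi=f(\alpha)$ is real and transcendental, and the data of Proposition \ref{prop_data} are fixed. We also fix $n\ge1$, $\omega>1$ and a sequence of integer vectors $(p_{0,\nu},\dots,p_{n,\nu})$ with
\begin{equation}\label{eq_app}
H_\nu=\max_l|p_{l,\nu}|\to\infty,\qquad|p_{0,\nu}+p_{1,\nu}\xi+\cdots+p_{n,\nu}\xi^n|\le H_\nu^{1-\omega}.
\end{equation}
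To prove $w_n(\xi)=n$ it suffices to deduce that $\omega\le n+1$.

By the archimedean places of $K$ we mean its embeddings $v$ in $\CC$, each with weight $\delta_v=1/[K:\QQ]$. A place $v$ above a prime $p$ extends $|\cdot|_p$ and has weight $\delta_v=[K_v:\QQ_p]/[K:\QQ]$. Fix a finite set $S$ of places, containing the archimedean ones, such that all $\gamma(\vz_0)$ are $S$-units. We use the Subspace Theorem of Schmidt and Schlickewei \cite[Chapter 7]{bg}.

\begin{known}{S}
For $v\in S$ let $L_{v,1},\dots,L_{v,M}$ be linearly independent linear forms in $M$ variables over $K$, the same for complex conjugate embeddings. For every $\varepsilon>0$, the non-zero $x\in K^M$ with
$$
\sum_{v\in S}\delta_v\sum_{i=1}^M\log|L_{v,i}(x)|_v+M\sum_{v\notin S}\delta_v\log\max_i|x_i|_v<-\varepsilon h(x_1:\dots:x_M)
$$
lie in finitely many proper subspaces.
\end{known}

To avoid repeated passage to subsequences, fix a non-principal ultrafilter on the indices $\nu$. Limits in $\nu$ and the words ``almost all $\nu$'' refer to it. Let $\Omega$ be the field of sequences $x=(x_\nu)$ in $K$ with $h(x_\nu)=O(\log H_\nu)$, two sequences being identified if they agree for almost all $\nu$. It contains $K$ and the elements $p_l=(p_{l,\nu})$.

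Define $k_\nu$ by $d^{k_\nu}\le\log H_\nu<d^{k_\nu+1}$. For an integer $j\ge0$, called the \emph{level}, put
$$
N_\nu=d^{k_\nu-j},\quad\vz=(\vz_{k_\nu-j}),\quad\Lambda=(\Lambda_{k_\nu-j}),\quad
\lambda=\lim\frac{\log H_\nu}{N_\nu}\ge d^j,\quad t=\omega\lambda.
$$
We shall eventually let $j\to\infty$. \emph{The constants in the bounds $O(1)$ below never depend on $j$.} The matrix $\Lambda_k$ is a product of matrices of affine heights $O(d^i)$, $i<k$. Hence $\Lambda$ has entries in $\Omega$, and
\begin{equation}\label{eq_ht}
\lim N_\nu^{-1}h(1:\Lambda_{k_\nu-j})=O(1).
\end{equation}

For $x\in\Omega$ and $v\in S$, and for a non-zero $K$-space $V\subset\Omega$ spanned by $x_1,\dots,x_M$, put
$$
\ell_v(x)=\lim\frac{\log|x_\nu|_v}{N_\nu},\qquad
\ell_0(V)=\lim\frac1{N_\nu}\sum_{v\notin S}\delta_v\log\max_i|x_{i,\nu}|_v.
$$
The second limit does not depend on the spanning set.

A \emph{norm} on a finite-dimensional $K$-space $U$ is a map $\|\cdot\|:U\to\RR\cup\{-\infty\}$ which equals $-\infty$ exactly at zero and satisfies $\|cx\|=\|x\|$ for $c\in K^\times$ and $\|x+x'\|\le\max\{\|x\|,\|x'\|\}$. Each $\ell_v$ is a norm. The \emph{weight} of a norm is the least sum of the norms of the elements of a basis. It equals $\sum_{a\in\RR}a\dim(U_{\le a}/U_{<a})$, where the subscripts bound the norm. If $U$ carries one norm for each $v\in S$, then $\wt(U)$ denotes the sum of their weights multiplied by $\delta_v$. For a subspace $W$, with the restricted and the quotient norms,
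\begin{equation}\label{eq_add}
\wt(U)=\wt(W)+\wt(U/W).
\end{equation}

\begin{lemma}\label{lem_sub}
Every non-zero finite-dimensional $V\subset\Omega$, with the norms $\ell_v$, satisfies
$$
\wt(V)+\ell_0(V)\dim V\ge0.
$$
Consequently, let $\pi:U\to\Omega$ be a non-zero linear map with kernel $W$ such that $\ell_v(\pi x)\le\|x\|_v+c_v$ for all $x\in U$ and $v\in S$. Then
\begin{equation}\label{eq_ker}
\wt(W)\le\wt(U)+\Big(\ell_0(\pi U)+\sum_{v\in S}\delta_vc_v\Big)\dim\pi U.
\end{equation}
\end{lemma}

\begin{proof}
Let $x=(x_1,\dots,x_M)$ be a basis of $V$, and let $L_{v,1}(x),\dots,L_{v,M}(x)$ be a basis of least weight for $\ell_v$. The $x_i$ are linearly independent over $K$. So for almost all $\nu$ the point $x_\nu$ avoids the subspaces in Theorem S, and the opposite inequality holds. Divide it by $N_\nu$, take the limit and let $\varepsilon\to0$. This proves the first claim. The second follows from \eqref{eq_add} with $V=\pi U$.
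\end{proof}

For $\gamma\in\Gamma$ put $\|\gamma\|_v=\log|\gamma(\vz_0)|_v=\ell_v(\gamma(\vz))$. The product formula reads $\sum_{v\in S}\delta_v\|\gamma\|_v=0$. For any field $\KKK\supset K$ and $X\in\KKK[\Gamma]$, let $\|X\|_v$ be the maximum of $\|\gamma\|_v$ over the monomials of $X$. Then $\|XX'\|_v=\|X\|_v+\|X'\|_v$.

For a finite-dimensional $K$-space $\AAA\subset\KKK$ and a set $\Pi\subset\Gamma$ write $\AAA[\Pi]=\bigoplus_{\gamma\in\Pi}\AAA\gamma$. If $\Pi$ is finite, then $\wt(\AAA[\Pi])=0$ by the product formula. A \emph{cube} in $\Gamma$ is a cube of exponents with respect to a fixed basis.

\begin{lemma}\label{lem_pos}
Every finite-dimensional $K$-space $\XXX\subset\KKK[\Gamma]$ has $\wt(\XXX)\ge0$.
\end{lemma}

\begin{proof}
Order $\Gamma$ and filter $\XXX$ by the largest monomial. On the quotient belonging to $\gamma$, every non-zero element has norm at least $\|\gamma\|_v$ at $v$. Apply \eqref{eq_add} and the product formula.
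\end{proof}

No quotient of two distinct numbers $\gamma(\vz_0)$ is a root of unity. By the Skolem--Mahler--Lech theorem, a non-trivial finite sum $\sum c_\gamma\gamma(\vz_0)^N$ therefore vanishes for only finitely many $N$. So evaluation at $\vz$ embeds $K(T)$ in $\Omega$. We next bound the degrees of linear relations over this field.

\begin{lemma}\label{lem_rel}
Let $u_0,\dots,u_l\in\Omega$ span a space of dimension $l$ over $K(\vz)$, and let $\lim N_\nu^{-1}h(1:u_{0,\nu}:\dots:u_{l,\nu})\le C$. Then there is a non-trivial relation $\sum P_i(\vz)u_i=0$ in which all $P_i\in K[\Gamma]$ are supported on the finite set $\{\gamma:h(\gamma(\vz_0))\le lC\}$.
\end{lemma}

\begin{proof}
The case $l=0$ is trivial. The ring $K[\Gamma]$ is factorial, so all relations are multiples of one relation $P=(P_0,\dots,P_l)$. We may assume that the monomial $1$ occurs in $P$. Put $\|P\|_v=\max_i\|P_i\|_v$.

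For a large cube $\Pi$, apply \eqref{eq_ker} to $U=K[\Pi]^{l+1}$ with the maximum norms and $\pi(X_0,\dots,X_l)=\sum X_i(\vz)u_i$. The kernel is $\XXX P$ for a space $\XXX\subset K[\Gamma]$. As $\Pi$ grows, $\dim\XXX=(1+o(1))|\Pi|$ and $\dim\pi U=(l+o(1))|\Pi|$. By Lemma \ref{lem_pos},
$$
\dim\XXX\cdot\sum_{v\in S}\delta_v\|P\|_v\le\wt(\XXX P)\le C\dim\pi U.
$$
So $\sum\delta_v\|P\|_v\le lC$. For a monomial $\gamma$ of $P$ we get $h(\gamma(\vz_0))=\sum\delta_v\max\{0,\|\gamma\|_v\}\le lC$.
\end{proof}

\section{Information about $\Lambda$}\label{sec_lambda}

The sequence $k_\nu$ may be very sparse. Nevertheless, the points $(\vz_{k_\nu-j},\Lambda_{k_\nu-j})$ inherit the independence found in Proposition \ref{prop_ind}. The \emph{locus} of a point with coordinates in $\Omega$ is the smallest closed subvariety over $\Qb$ which contains its $\nu$th term for almost all $\nu$. It is irreducible and defined over $K$.

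\begin{proposition}\label{prop_locus}
For every large level $j$, the locus of $(\vz,\Lambda)$ has the form $T\times Z$, where $ZG=Z$.
\end{proposition}

\begin{proof}
Put $E=\Qb(T)$. Let $I_j\subset E[Y]$ be the prime ideal of polynomials which vanish at the point $(\vz,\Lambda)$ of level $j$. It is spanned by polynomials over $K(T)$. The map $\Phi$ sends the point of level $j+1$ to the point of level $j$, so $\Phi^*I_j\subset I_{j+1}$. Note that $\Phi^*$ is a finite extension of the field of coefficients followed by an invertible linear change of the variables $Y$. In particular, the varieties over $E$ defined by the ideals $I_j$ all have the same dimension.

Choose $b$ such that $I_0$ is generated in degrees at most $b$. Let $J_j$ be the $E$-space of elements of $I_j$ of degree at most $b$. It contains the pull-backs of generators of $I_0$. By comparing dimensions, $I_j$ is a minimal prime over the ideal generated by $J_j$.

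We claim that $J_j$ is stable under $\Theta$ for large $j$. The numbers $\dim_EJ_j$ are non-decreasing and bounded, so they equal some $l$ for $j\ge j_0$. Then $J_j$ is spanned by $(\Phi^{j-j_0})^*J_{j_0}$. Hence it is stable under all $\tau_\zeta^*$ with $\zeta^{d^{j-j_0}}=1$.

On the other hand, $J_j$ has a basis consisting of relations among minimal dependent sets of monomials in $\Lambda$. By \eqref{eq_ht} and Lemma \ref{lem_rel}, this basis can be chosen in a finite-dimensional $\Qb$-space $\mathcal P\subset E[Y]$ which does not depend on $j$. For $a\ge0$ consider the tuples $(P_1,\dots,P_l)\in\mathcal P^l$ such that
$$
\tau_\zeta^*P_i\wedge P_1\wedge\dots\wedge P_l=0\qquad\mbox{for all $i$ and all $\zeta$ with }\zeta^{d^a}=1,
$$
the exterior product being taken over $E$. These tuples form a decreasing sequence of Zariski closed sets, which is constant for $a\ge a_0$. The claim follows for $j\ge j_0+a_0$.

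The group $\Theta$ now permutes the finitely many minimal primes over $J_j$, so it fixes $I_j$. Let $(z_0,Y)$ be a point of the locus with $z_0$ admissible. The locus contains the orbit of this point, so by Proposition \ref{prop_ind} it contains $T\times YG$. Admissible points are dense in $T$, since $z_0$ is admissible when all $x_i(z_0)$ have large height. The locus is irreducible and dominates $T$, so such points $(z_0,Y)$ are dense in it. Thus it equals $T\times Z$, where $Z$ is the closed set of those $Y$ for which $T\times YG$ lies in the locus.
\end{proof}

We assume from now on that $j$ is large, and put $\KKK=K(\Lambda)\subset\Omega$. By Proposition \ref{prop_locus}, \emph{evaluation at $\vz$ is injective on $\KKK[\Gamma]$.}

Let $\AAA_b\subset\KKK$ be the $K$-span of the monomials of degree at most $b$ in the entries of $\Lambda$. By \eqref{eq_ht},
\begin{equation}\label{eq_ev}
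\ell_v(X(\vz))\le\|X\|_v+O_b(1)\quad\mbox{for }X\in\AAA_b[\Gamma],\qquad\ell_0(V)\le O_b(1),
\end{equation}
where $V$ is any space spanned by finitely many elements $p_lX(\vz)$ with such $X$. Moreover, $1\le\dim\AAA_b\le(b+1)^{m^2}$. So for any $\varepsilon\in(0,1/2)$ and $b_0\ge1$ there is $b\ge b_0$, bounded in terms of $\varepsilon$, $b_0$ and $m$ only, with
\begin{equation}\label{eq_fol}
\dim\AAA_{b-b_0}\ge(1-\varepsilon)\dim\AAA_b.
\end{equation}

The series that we shall approximate are
$$
a_\sigma=\ve_\sigma\Lambda F_\sigma\in\KKK((y_\sigma)),\qquad\sigma\in\Sigma.
$$
Their coefficients lie in $\AAA_1$. We regard series in different monomials as formal sums of elements of $\Gamma$. Thus two series in independent monomials are equal only if they are the same constant.

Let $\FFF_y\subset K((y))$ be the $K$-span of $1$ and of the entries of all $F_\sigma$ with $y_\sigma=y$. It has a finite basis whose elements have distinct orders. So there is an integer $C_0$ such that, for all $y$ and every field $\KKK'\supset K$, each non-zero series in $\KKK'\FFF_y$ has order between $-C_0$ and $C_0$. Put
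$$
\EEE=\{y_\sigma^i:\sigma\in\Sigma,\ |i|\le C_0\},\qquad C_1=\max_{v\in S,\,\gamma\in\EEE}\|\gamma\|_v.
$$
Neither depends on $j$.

We write $a^\flat$ for the truncation of a series $a$ at a large order, which depends on $j$ and exceeds $C_0$. If $\sigma=\sigma(v)$, then $\|y_\sigma\|_v<0$. By Proposition \ref{prop_data}(d), \eqref{eq_app} and \eqref{eq_ht}, we can choose this order so large that
\begin{equation}\label{eq_small}
\ell_v\big(p_0+p_1a_\sigma^\flat(\vz)+\cdots+p_na_\sigma^\flat(\vz)^n\big)\le\lambda-t\qquad\mbox{for }\sigma=\sigma(v).
\end{equation}
Whatever its value, the following two properties hold.
\begin{enumerate}
\item[(P1)] If $\sigma=\sigma(v)$ and $0\ne a\in\KKK'\FFF_{y_\sigma}$, then $-C_1\le\|a^\flat\|_v\le C_1$.
\item[(P2)] Let $\Gamma$ be an ordered group with $y_\sigma,y_{\sigma'}>1$. If $a\in\KKK'\FFF_{y_\sigma}$ and $a'\in\KKK'\FFF_{y_{\sigma'}}$ are distinct, then $a^\flat-a'^\flat$ is non-zero and its least monomial lies in $\EEE$.
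\end{enumerate}
For (P2) with $y_\sigma\ne y_{\sigma'}$, note that these monomials are independent. So the non-constant parts of $a$ and $a'$ have disjoint supports, and they again lie in $\KKK'\FFF_{y_\sigma}$ and $\KKK'\FFF_{y_{\sigma'}}$.

\begin{lemma}\label{lem_move}
No series $a_\sigma$ is constant. For each $i$ there is a morphism of varieties $g_i:\Gm\to G_i$ such that, for every $\sigma$ in the $i$th line,
$$
a_\sigma[u]=\ve_\sigma\Lambda g_i(u)F_\sigma
$$
is a non-constant Laurent polynomial in $u$. Its coefficients lie in $\KKK'\FFF_{y_\sigma}$, where $\KKK'=\Qb(Z)$.
\end{lemma}

\begin{proof}
Write $F_\sigma=\sum_lf_l\vf_l$, where $f_0=1,f_1,\dots$ is a basis of $\FFF_{y_\sigma}$ and the columns $\vf_l\in K^m$ are supported in the $i$th block. If $a_\sigma$ is constant, then $\ve_\sigma\Lambda_k\vf_l=0$ for all $l\ge1$ and some $k$. By Proposition \ref{prop_data}(d), $\xi$ is then algebraic, which is false.

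Suppose that all functions $g\mapsto\ve_\sigma\Lambda g\vf_l$ are constant on $G_i$. We can substitute for $g$ the $i$th block of $c_\zeta$. The identity $F_\sigma(z)=c_\zeta(z)F_\sigma(\zeta z)$ then shows that $a_\sigma$ is invariant under $y_\sigma\mapsto\eta y_\sigma$ for all $\eta\in\Theta_1$. So $a_\sigma$ is constant, a contradiction.

A connected linear algebraic group has a dense open subset isomorphic, as a variety, to a torus. On such a subset of $G_i$ each $\ve_\sigma\Lambda gF_\sigma$ is a non-constant Laurent polynomial in the coordinates $u_1,u_2,\dots$. It remains non-constant under the substitution $u_l=u^{L^l}$ with $L$ large.
\end{proof}

Since $ZG=Z$, the map $(Y,u)\mapsto Yg_i(u)$ sends $Z\times\Gm$ onto $Z$. Hence $\Lambda\mapsto\Lambda g_i(u)$ defines a field embedding
$$
\iota_i:\KKK\to\KKK'(u).
$$
It sends $a_\sigma$ to $a_\sigma[u]$ if $\sigma$ lies in the $i$th line, and it fixes all the other $a_\sigma$.

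\section{Irrationality exponents of $f(\alpha)$}\label{sec_roth}

In this section $n=1$. For $(P,Q)\in\KKK[\Gamma]^2$ and $v\in S$ define
$$
\|(P,Q)\|_v=\begin{cases}
\max\{\|P-a_{\sigma(v)}^\flat Q\|_v+t,\ \|Q\|_v\}&\mbox{if $v$ is archimedean},\\
\max\{\|P\|_v,\ \|Q\|_v\}&\mbox{otherwise}.
\end{cases}
$$

\begin{lemma}\label{lem_ord}
Let $D\ge2$ and let $R$ be a ray. There is a total group order on $\Gamma$ for which the set $\Sigma_+=\{\sigma\notin R:y_\sigma>1\}$ has at least $|\Sigma|/2$ elements.
\end{lemma}

\begin{proof}
If every line has two rays, take any order in which the monomial of $R$ is less than $1$. Otherwise there are $D-1$ rays apart from $R$, and their monomials are pairwise independent. Take a real linear form on $\Gamma$ which vanishes on exactly one of these monomials. Up to sign, it is positive on at least $(D-2)/2$ of the rest. A suitable small perturbation is injective on $\Gamma$ and positive on at least $D/2$ of the monomials. It defines the required order.
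\end{proof}

The next proposition is the function field form of Theorem \ref{th1}.

\begin{proposition}\label{prop_fun}
If $D\ge2$, then every non-zero pair $(P,Q)\in\KKK[\Gamma]^2$ satisfies
$$
\sum_{v\in S}\delta_v\|(P,Q)\|_v\ge\frac t2-O(1),
$$
with a constant which does not depend on $P$, $Q$ or $j$.
\end{proposition}

\begin{proof}
For each ray $R$ and each $u_0\in\{0,\infty\}$, count the $\sigma\in R$ for which $a_\sigma[u]$ has a pole at $u_0$. Choose $(R,u_0)$ for which this number takes its largest value $m_0$. We may assume that $R$ lies in the first line and, after replacing $u$ by $1/u$, that $u_0=\infty$. Let $\Sigma_\infty$ be the set of all $\sigma$ in the first line for which $a_\sigma[u]$ has a pole at $\infty$. Then
$$
|R\cap\Sigma_\infty|=m_0,\qquad|\Sigma_\infty|\le|\Sigma|/D\le|\Sigma|/2.
$$
For $\sigma\in\Sigma_\infty$ let $a^*_\sigma$ be the leading coefficient of $a_\sigma[u]$. For $\sigma\notin\Sigma_\infty$ let $\bar a_\sigma$ be the value of $\iota_1a_\sigma$ at $u=\infty$. Outside the first line $\bar a_\sigma=a_\sigma$.

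Divide $(\iota_1P,\iota_1Q)$ by a power of $u$ so that it has a finite non-zero value $(P_0,Q_0)\in\KKK'[\Gamma]^2$ at $u=\infty$. The embedding $\iota_1$ preserves supports, and evaluation at $\infty$ can only shrink them. Hence the monomials of $P_0$ and $Q_0$ occur in $P$ and $Q$ respectively, and
\begin{equation}\label{eq_lim}
\|P-a_\sigma^\flat Q\|_v\ge\begin{cases}
\|P_0-\bar a_\sigma^\flat Q_0\|_v&\mbox{if }\sigma\notin\Sigma_\infty,\\
\|a_\sigma^{*\flat}Q_0\|_v&\mbox{if }\sigma\in\Sigma_\infty.
\end{cases}
\end{equation}

Order $\Gamma$ as in Lemma \ref{lem_ord}. Let $\gamma_0$ be the least monomial of $Q_0$ if $Q_0\ne0$, and any monomial of $P_0$ otherwise. By (P1), for all $v\in S$,
$$
\|(P,Q)\|_v\ge\max\{\|P\|_v,\|Q\|_v\}-C_1\ge\|\gamma_0\|_v-C_1.
$$
Call $\sigma$ \emph{far} if $\|P-a_\sigma^\flat Q\|_v\ge\|\gamma_0\|_v-C_1$ for all $v$ with $\sigma(v)=\sigma$. At such places the last lower bound improves by $t$. By the product formula for $\gamma_0$, it suffices to show that at least half of the elements of $\Sigma$ are far.

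\medskip\noindent{\bf The case $Q_0=0$.} By \eqref{eq_lim}, every $\sigma\notin\Sigma_\infty$ is far, and we are done.

\medskip\noindent{\bf The case $Q_0\ne0$.} By \eqref{eq_lim} and (P1), every $\sigma\in\Sigma_\infty$ is far. Let $\Sigma'$ be the set of elements of $\Sigma_+$ which are not far. It is disjoint from $\Sigma_\infty$.

Suppose that $\bar a_\sigma\ne\bar a_{\sigma'}$ for some $\sigma,\sigma'\in\Sigma'$. By (P2), the least monomial of $(\bar a_\sigma^\flat-\bar a_{\sigma'}^\flat)Q_0$ lies in $\gamma_0\EEE$. It occurs in $P_0-\bar a_\sigma^\flat Q_0$ or in $P_0-\bar a_{\sigma'}^\flat Q_0$. So $\sigma$ or $\sigma'$ is far, a contradiction. Thus all $\bar a_\sigma$ with $\sigma\in\Sigma'$ coincide.

We deduce that $|\Sigma'|\le m_0$. First let $\Sigma'$ contain an element $\sigma$ of the $i$th line with $i\ne1$. Since $\bar a_\sigma=a_\sigma$ is not constant, $\Sigma'$ lies in the ray of $\sigma$. Applying $\iota_i$, we see that the Laurent polynomials $a_{\sigma'}[u]$ with $\sigma'\in\Sigma'$ coincide. They are not constant, so they have a common pole at $0$ or at $\infty$. Next let $\Sigma'$ lie in the first line. Then it lies in one ray, because $y_\sigma>1$ on $\Sigma'$. Each $a_\sigma[u]$ with $\sigma\in\Sigma'$ is non-constant and has no pole at $\infty$, so it has a pole at $0$. In both situations the maximality of $m_0$ gives $|\Sigma'|\le m_0$.

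The disjoint sets $\Sigma_+\setminus\Sigma'$ and $R\cap\Sigma_\infty$ consist of far elements. Together they have at least $|\Sigma_+|\ge|\Sigma|/2$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Assume the first condition and let $\xi=f(\alpha)\in\RR\setminus\QQ$. If $\xi$ is algebraic, Roth's theorem applies. Otherwise consider a sequence \eqref{eq_app} with $n=1$. We have $p_1\ne0$, and $D\ge2$ by \eqref{eq_D}.

Fix $\varepsilon\in(0,1/2)$ and a large level $j$, and choose $b$ as in \eqref{eq_fol} with $b_0=1$. Let $\Pi\subset\Gamma$ be a cube, and let $\Pi'$ be the union of $\Pi$ and of its translates by the monomials of all $a_\sigma^\flat$. Put
$$
U=\AAA_b[\Pi']\oplus\AAA_{b-1}[\Pi],\qquad M'=\dim\AAA_b[\Pi'],\qquad M=\dim\AAA_{b-1}[\Pi].
$$
We take $\Pi$ so large that $(1-2\varepsilon)M'\le M\le M'$. Each map $(P,Q)\mapsto(P-a_\sigma^\flat Q,Q)$ is an automorphism of $U$. The archimedean weights $\delta_v$ add up to one, so $\wt(U)=tM'$.

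Define $\pi:U\to\Omega$ by
$$
\pi(P,Q)=p_1P(\vz)+p_0Q(\vz)=p_1\cdot(P-a_\sigma^\flat Q)(\vz)+\big(p_0+p_1a_\sigma^\flat(\vz)\big)Q(\vz).
$$
By \eqref{eq_ev} and \eqref{eq_small}, Lemma \ref{lem_sub} applies with $c_v=\lambda-t+O_\varepsilon(1)$ at the archimedean places and $c_v=O_\varepsilon(1)$ at the others. The map $\pi$ is injective on the first summand of $U$, so $M''=\dim\pi U\ge M'$.

Let $W=\ker\pi$. Evaluation at $\vz$ is injective, so any two elements of $W$ are proportional over the fraction field of $\KKK[\Gamma]$. This ring is factorial. Hence $W=\XXX\cdot(P,Q)$ for a non-zero pair $(P,Q)$ and a $K$-space $\XXX\subset\KKK[\Gamma]$. Lemma \ref{lem_pos} and Proposition \ref{prop_fun} give
$$
\wt(W)=\wt(\XXX)+\dim W\sum_{v\in S}\delta_v\|(P,Q)\|_v\ge\Big(\frac t2-O(1)\Big)\dim W.
$$
Since $\dim W=M+M'-M''\le M''$, inequality \eqref{eq_ker} yields
$$
\frac t2(M+M'-M'')\le tM'+\big(\lambda-t+O_\varepsilon(1)\big)M''.
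$$
Therefore
$$
\frac t2-\lambda\le\frac t2\cdot\frac{M'-M}{M''}+O_\varepsilon(1)\le\varepsilon t+O_\varepsilon(1).
$$
Divide by $\lambda\ge d^j$, let $j\to\infty$, and then let $\varepsilon\to0$. We get $\omega\le2$, so $\mu(\xi)=2$.

Conversely, let $\alpha^N+\alpha^{-N}\in\QQ$. Consider the Mahler function
$$
f(z)=\sum_{k=0}^\infty\frac{z^{Nd^k}}{1+z^{2Nd^k}}.
$$
All terms of $f(\alpha)$ are rational. For large $k$, the sum $r_k$ of the terms up to the $k$th satisfies
$$
h(r_k)\le4Nd^kh(\alpha)+O(k),\qquad0<|f(\alpha)-r_k|\le2|\alpha|^{Nd^{k+1}}.
$$
So for large $d$ the real number $f(\alpha)$ is irrational and $\mu(f(\alpha))\ge d\log(1/|\alpha|)/(4h(\alpha))$. This bound tends to infinity with $d$.
\end{proof}

\section{The exponents $w_n$}\label{sec_wn}

When all $y_\sigma$ lie in an open half-space, all the series $a_\sigma$ can be expanded at one point. A Vandermonde determinant then handles every $n$.

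\begin{proposition}\label{prop_wn}
Suppose that some real linear form on $\Gamma$ is positive on all $y_\sigma$. Suppose also that, at every large level, no series occurs more than $|\Sigma|/(n+1)$ times among the $a_\sigma$. Then $\omega\le n+1$ in \eqref{eq_app}.
\end{proposition}

\begin{proof}
The linear forms which are positive on all $y_\sigma$ form a non-empty open cone. It contains a basis of the dual lattice: take a primitive vector in it, complete it to a basis, and add large multiples of it to the other vectors. So $\Gamma$ has a basis $z_1,\dots,z_r$ in which all $y_\sigma$ have non-negative exponents. Order $\Gamma$ lexicographically and write $\AAA_b[z]$ for the polynomials in $z_1,\dots,z_r$ with coefficients in $\AAA_b$. Put
$$
\va_\sigma=y_\sigma^{nC_0}\big(1,a_\sigma^\flat,\dots,(a_\sigma^\flat)^n\big)\in\AAA_n[z]^{n+1}.
$$
If $a_{\sigma_0},\dots,a_{\sigma_n}$ are distinct, then $\Delta=\det(\va_{\sigma_0},\dots,\va_{\sigma_n})$ is non-zero by (P2) and the Vandermonde formula. Moreover, the exponents of its least monomial lie in $[0,C_2]$ for an integer $C_2$ independent of $j$.

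Fix $\varepsilon\in(0,1/2)$ and a large level $j$. Choose $b$ as in \eqref{eq_fol} with $b_0=n^2+n$. Choose an integer $L=L(\varepsilon)>C_2$ with $(1-C_2/L)^r\ge1-\varepsilon$. Let $\Pi$ be the cube of monomials with exponents in $[0,L)$, put $M=\dim\AAA_b[\Pi]$, and let $\mathfrak m$ be the ideal $(z_1^L,\dots,z_r^L)$ of $\KKK[z]$.

For a large integer $L'$, the cubes
$$
\gamma_c\Pi,\qquad\gamma_c=z_1^{Lc_1}\cdots z_r^{Lc_r},\quad c\in\{0,\dots,L'-1\}^r,
$$
tile a cube $\Pi'$. Put $\pi(X_0,\dots,X_n)=\sum p_lX_l(\vz)$ and $V=\pi(\AAA_b[\Pi']^{n+1})$. Some $p_l$ is non-zero and evaluation is injective, so $\dim V\ge ML'^r$.

Order the indices $c$ lexicographically. Filter $V$ by the images of the vectors supported on $\bigcup_{c'\ge c}\gamma_{c'}\Pi$, and let $V_c$ be the successive quotients. The rule $X\mapsto\pi(\gamma_cX)$ for $X\in\AAA_b[\Pi]^{n+1}$ defines a surjection
$$
\pi_c:(\AAA_b[z]\bmod\mathfrak m)^{n+1}\to V_c.
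$$
By \eqref{eq_ev}, the quotient norm on $V_c$ is at most $\|\gamma_c\|_v+\lambda+O_\varepsilon(1)$ at archimedean $v$, and at most $\|\gamma_c\|_v+O_\varepsilon(1)$ at the other $v\in S$.

Call $c$ \emph{inner} if all products of $\gamma_c\Pi$ with monomials of the vectors $\va_\sigma$ lie in $\Pi'$. For large $L'$, all but at most $\varepsilon L'^r$ indices are inner. For inner $c$ put
$$
V_{c,\sigma}=\pi_c\big(\AAA_{b-n}[z]\va_\sigma\bmod\mathfrak m\big).
$$
Multiplication by $\gamma_c$ takes monomials of $\mathfrak m$ into later cubes. So each element of $V_{c,\sigma}$ is the class of $\pi(\gamma_cX\va_\sigma)$ for some $X\in\AAA_{b-n}[\Pi]$. By \eqref{eq_small}, its norm at the places with $\sigma(v)=\sigma$ is at most $\|\gamma_c\|_v+\lambda-t+O_\varepsilon(1)$. The product formula for $\gamma_c$ gives
\begin{equation}\label{eq_block}
\wt(V_c)\le\big(\lambda+O_\varepsilon(1)\big)\dim V_c-\frac t{|\Sigma|}\sum_{\sigma\in\Sigma}\dim V_{c,\sigma}.
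\end{equation}

Let $a_{\sigma_0},\dots,a_{\sigma_n}$ be distinct. The cofactors in $\Delta$ lie in $\AAA_{n^2}[z]$. By Cramer's rule, $\sum_lV_{c,\sigma_l}$ contains the image under $\pi_c$ of $(\Delta\AAA_{b-b_0}[z])^{n+1}$. If $X\ne0$ has all its exponents below $L-C_2$, then the least monomial of $\Delta X$ lies in $\Pi$, so $\Delta X\notin\mathfrak m$. Hence $\Delta\AAA_{b-b_0}[z]$ has dimension at least $(1-2\varepsilon)M$ modulo $\mathfrak m$, and
$$
\sum_{l=0}^n\dim V_{c,\sigma_l}\ge\dim V_c-2\varepsilon(n+1)M.
$$

Divide $\RR/\ZZ$ into $|\Sigma|$ equal half-open arcs, and label them by $\Sigma$ so that equal series occupy consecutive arcs. By the second hypothesis, for every $x$ the points $x+l/(n+1)$, $0\le l\le n$, select distinct series. Averaging the last inequality over $x$ and using \eqref{eq_block}, we get for inner $c$
$$
\wt(V_c)\le\Big(\lambda-\frac t{n+1}+O_\varepsilon(1)\Big)\dim V_c+2\varepsilon tM.
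$$
For the other $c$ the same bound holds with $tM$ in place of $2\varepsilon tM$, because $\dim V_c\le(n+1)M$. Sum over $c$ and apply \eqref{eq_add}, \eqref{eq_ev} and Lemma \ref{lem_sub}. Since $\dim V\ge ML'^r$, we obtain
$$
0\le\lambda-\frac t{n+1}+3\varepsilon t+O_\varepsilon(1).
$$
Divide by $\lambda$, let $j\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Proposition \ref{prop_data}(c), the linear form $\gamma\mapsto\log|\mathrm{N}_{K/\QQ}\gamma(\vz_0)|$ is non-zero and has the same sign on all $y_\sigma$. In particular, the monomials of different rays are independent. By Lemma \ref{lem_move}, series $a_\sigma$ from different rays are distinct. Each ray has $|\Sigma|/\deg(\alpha^{n_0})\le|\Sigma|/(n+1)$ elements, so Proposition \ref{prop_wn} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
As $\alpha$ is rational, all $y_\sigma$ coincide, and the first hypothesis of Proposition \ref{prop_wn} holds. An equality $a_\sigma=a_{\sigma'}$ amounts to finitely many linear conditions on $\Lambda$. So it implies $\ve_\sigma\Lambda_kF_\sigma=\ve_{\sigma'}\Lambda_kF_{\sigma'}$ for some $k$. By Proposition \ref{prop_data}(e),
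\begin{equation}\label{eq_conj}
a_\sigma=a_{\sigma'}\quad\Longrightarrow\quad\xi_{\rho\sigma}=\xi_{\rho\sigma'}\ \mbox{ for all }\rho\in\Sigma.
\end{equation}

Let $\mu(\xi)>2$. By Proposition \ref{prop_wn} with $n=1$, at some level the $a_\sigma$ coincide on a set $\Sigma'$ with $|\Sigma'|>|\Sigma|/2$. By \eqref{eq_conj}, the function $\sigma\mapsto\xi_\sigma$ is constant on each translate $\rho\Sigma'$. These translates cover $\Sigma$ and any two of them meet, so $\xi_\sigma=\xi$ for all $\sigma$. Writing $\beta=\alpha^N$, we get $\xi=g(\alpha)$ for the Mahler function
$$
g(z)=\frac1{|\Sigma|}\sum_{\sigma\in\Sigma}(\sigma\ve)(\sigma F)(z^N)\in\QQ[[z]].
$$

For the second part write $P(X)=\sum\theta_lX^l$. Apply Lemma \ref{lem_norm} over $\QQ$ to the functions $f^l$ and take the direct sum of their systems. This gives $\xi^l=\ve^{(l)}F(\beta)$, where $F$ and the rows $\ve^{(l)}$ have rational coefficients. Now carry out the whole construction for the real transcendental number $P(\xi)$, with $\ve=\sum\theta_l\ve^{(l)}$ in \eqref{eq_rep}. The numbers in \eqref{eq_conj} become the values at $\xi$ of the conjugates of $P$. Since $\xi$ is transcendental, $a_\sigma=a_{\sigma'}$ implies $\sigma P=\sigma'P$. The polynomial $P$ has at least $n+1$ conjugates, each arising equally often. So Proposition \ref{prop_wn} gives $w_n(P(\xi))=n$.
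\end{proof}

\end{document}
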